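\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,yhmath}
\usepackage[margin=1in]{geometry}
\newcommand{\OO}{\mathcal O}\newcommand{\bP}{\mathbb P}\newcommand{\bA}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bH}{\mathbb H}
\newcommand{\bD}{\mathbb D}\newcommand{\sB}{\mathcal B}\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}\newcommand{\sE}{\mathcal E}\newcommand{\sF}{\mathcal F}
\newcommand{\sJ}{\mathcal J}\newcommand{\sL}{\mathcal L}\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}\newcommand{\sV}{\mathcal V}\newcommand{\sY}{\mathcal Y}
\newcommand{\hot}{\mathbin{\widehat\otimes}}\newcommand{\ul}{\underline}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\JL}{JL}\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\DR}{DR}\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Nrd}{Nrd}
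\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\act}{act}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Composition Series for Functions on the Drinfeld Tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a $p$-adic field and let $\rho$ be an irreducible smooth representation of the unit group of the division algebra of invariant $1/n$ over $F$. We determine all closed subrepresentations of the locally analytic representation of $\GL_n(F)$ dual to the $\rho$-part of the functions on the Drinfeld tower. If the Jacquet--Langlands transfer of $\rho$ is attached to a segment of length $s$, this representation is admissible and uniserial of length $s$. All but one of its Jordan--H\"older factors are induced, in an explicit way, from Drinfeld towers of smaller dimension.
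\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\bQ_p$, let $G=\GL_n(F)$, and let $D$ be the central division algebra of invariant $1/n$ over $F$. Removing the $F$-rational hyperplanes from $\bP^{n-1}$ leaves the Drinfeld symmetric space $\Omega$. It is the base of the \emph{Drinfeld tower}
\[
\Omega\leftarrow\sM\leftarrow\sM_1\leftarrow\sM_2\leftarrow\cdots
\]
of $G\times D^\times$-equivariant \'etale coverings, which we consider over a sufficiently large finite extension $K$ of $F$. Taylor \cite[Thm.~A]{Tay} proved that
\[
\rho\longmapsto\sV_\rho=\Hom_{D^\times}(\rho,f_*\OO_{\sM_\infty})
\]
embeds the finite dimensional smooth representations of $D^\times$ as a full subcategory, stable under subquotients, of the $G$-equivariant vector bundles with connection on $\Omega$. The question behind his work is the structure of the locally analytic representation
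\[
\Pi(\rho)=\Gamma(\Omega,\sV_\rho)'
\]
of $G$, for $\rho$ irreducible.

When $\rho$ is a character, the answer comes from the work of Schneider--Teitelbaum \cite{ST02}, Orlik \cite{Orl} and Orlik--Strauch \cite{OS}. The other known cases have $n=2$. For $F=\bQ_p$, Dospinescu--Le Bras \cite{DLB} proved admissibility and irreducibility when $\dim\rho>1$, using the $p$-adic Langlands correspondence. For general $F$, Patel--Schmidt--Strauch \cite{PSS} proved admissibility for the first covering, Ardakov--Wadsley \cite{AW} determined the length for torsion line bundles, and Qiu--Su \cite[\S6.2]{QS} proved admissibility at higher level by global methods. For general $n$, Li--Su--Wu \cite{LSW} recently showed that $\Pi(\rho)$ is of compact presentation, and they record admissibility as open.

We determine the lattice of closed subrepresentations for all $F$, $n$ and $\rho$. The Jacquet--Langlands transfer of $\rho$ is a generalised Steinberg representation: there are a factorisation $n=sd$ and a supercuspidal representation $\pi$ of $\GL_d(F)$ with $\JL(\rho)=\St[1,s]$. Here $\St[i,j]$ is the generic constituent of $\pi\nu^i\times\dots\times\pi\nu^j$, and $\nu=|\det|$.

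\begin{thmA}
Suppose that $\JL(\rho)=\St[1,s]$. Then $\Pi(\rho)$ is admissible, and its closed subrepresentations form a chain
\[
0=\Pi_0\subsetneq\Pi_1\subsetneq\dots\subsetneq\Pi_s=\Pi(\rho).
\]
In particular, $\Pi(\rho)$ is topologically irreducible if and only if $\JL(\rho)$ is supercuspidal.
\end{thmA}

Thus the criterion $\dim\rho>1$, known for $\GL_2(\bQ_p)$, is correct for every prime $n$ and fails for every composite $n$.

We describe the factors using Ardakov's coadmissible equivariant $\sD$-modules \cite{Ard1}. The direct image $\sJ(\rho)$ of $\sV_\rho$ on $\bP^{n-1}$ turns out to be such a module, and it has a unique simple submodule $\sL(\rho)$. Given a module $\sF$ on $\bP^{h-1}$ and an admissible smooth representation $\tau$ of $\GL_{n-h}(F)$, we may push forward to $\bP^{n-1}$ and induce from the stabiliser of $\bP^{h-1}$. We call the result $\sF\times\tau$ (Definition \ref{def:times}). For $\sF=\OO$ this is the geometric form of the Orlik--Strauch construction. Write $\rho[i,j]$ for the representation with transfer $\St[i,j]$.

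\begin{thmB}
Let $\rho=\rho[1,s]$. The composition factors of $\sJ(\rho)$, starting from the socle, are
\[
\sL_k=\sL(\rho[1,s-k])\times\St[s-k+1,s],\qquad k=0,1,\dots,s-1,
\]
and $\Pi_{s-k}/\Pi_{s-k-1}\cong\Gamma(\bP^{n-1},\sL_k)'$.
\end{thmB}

These factors belong to a larger family of irreducible representations.

\begin{thmC}
Let $1\le h\le n$. Let $\rho'$ be an irreducible smooth representation of the unit group of the division algebra of invariant $1/h$, and let $\tau$ be an irreducible smooth representation of $\GL_{n-h}(F)$. Then $\Gamma(\bP^{n-1},\sL(\rho')\times\tau)'$ is admissible and topologically irreducible, and it determines $(h,\rho',\tau)$.
\end{thmC}

\subsection*{Extension Spaces}
The idea of studying $\sJ(\rho)$ through localisation and the Kashiwara and induction equivalences comes from \cite{AW}. The shape of Theorem B is modelled on Boyer's filtration of $\ell$-adic Harris--Taylor sheaves \cite{Boy}.

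We control $\sJ(\rho)$ along the boundary of $\Omega$ by Jacquet functors, defined by relative de Rham cohomology. For $n=a+h$, these are computed on the space $\sY$ of stable extensions
\[
0\to\OO^a\to\sE\to\OO(1/h)\to0
\]
on the Fargues--Fontaine curve, an open part of a chart of Fargues--Scholze \cite{FS}. Let $c_a(\rho)$ be its normalised compactly supported de Rham cohomology with coefficients in $\rho$. The main technical result is the following, in which $Z[i,j]$ is the Zelevinsky dual of $\St[i,j]$.

\begin{thmD}
Let $\rho=\rho[1,s]$ and $0<a<n$. Then $H^i(c_a(\rho))=0$ unless $a=jd$ and $0\le i\le j$. In that case it is the irreducible representation
\[
E_{j,i}=\bigl(Z[1,i]\times\St[s-j+i+1,s]\bigr)\boxtimes\rho[i+1,s-j+i].
\]
\end{thmD}

Comparison with $\ell$-adic cohomology gives only the Euler characteristic of $c_a(\rho)$. A pair of cancelling terms could give an extra composition factor of $\sJ(\rho)$, so the essential point is to exclude cancellation. We do this by twisting with unipotent connections, as in Beilinson's construction of nearby cycles \cite{Bei}.

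\subsection*{Outline of the Paper}
Section 2 states the results we quote. They include recent foundational work on de Rham stacks and motives \cite{ABLRS,Aok,Sch1,Sch2}. Section 3 develops induction and Jacquet functors for equivariant $\sD$-modules. Section 4 proves Theorem D. Section 5 returns to the Drinfeld tower and proves Theorems A, B and C.

\section{Preliminary Notions}

\subsection{Notation}
Let $\varpi$ be a uniformiser of $F$ and $q$ the cardinality of its residue field. We assume that $K$ contains $q^{1/2}$ and the unramified extensions of $F$ of degree at most $n$, and we write $\kappa$ for its residue field. Irreducible smooth representations are understood to be absolutely irreducible. Whenever we consider $\rho=\rho[1,s]$, we take $K$ so large that $\pi$ and all $\rho[1,j]$ with $j\le s$ are defined over it.

Topological vector spaces are regarded as solid vector spaces. On Fr\'echet spaces, the duality $M\mapsto M'$ is fully faithful, and it preserves and reflects exactness \cite[\S3]{RR}.

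Put $G_a=\GL_a(F)$. We write $\times$ for normalised parabolic induction. We write $r_a$ for the normalised Jacquet functor of the stabiliser of an $a$-dimensional subspace. In $G_n$ this stabiliser has modulus character $\delta_a=\nu^{n-a}\boxtimes\nu^{-a}$. On division algebras, $\nu$ means $|\Nrd|$.

We say that a representation contains the \emph{word} $(i_1,\dots,i_m)$ if $\pi\nu^{i_1}\boxtimes\dots\boxtimes\pi\nu^{i_m}$ occurs in its Jacquet module. We use the following facts from \cite{Zel}, and omit empty segments from all products.
\begin{itemize}
\item A word without repeated letters occurs in exactly one irreducible representation.
\item The only word of $Z[i,j]$ is $(i,\dots,j)$, and the only word of $\St[i,j]$ is $(j,\dots,i)$.
\item For $l>i+1$, the product $Z[1,i]\times\St[l,s]$ is irreducible. Its words are the shuffles of the words of its factors, and it is generic if and only if $i\le1$.
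\end{itemize}

\subsection{De Rham Sheaves and Motives}
For a v-stack $Z$ over $K$, let $D(Z)$ be the derived category of solid quasi-coherent sheaves on its analytic de Rham stack \cite{ABLRS}. We apply this to stacks obtained from subspaces of rigid spaces by pro-\'etale coverings and quotients by locally profinite groups, for which the finite dimensionality hypotheses of \cite{ABLRS} hold. For $Z$ over $\kappa$, put $Z_K=Z\times_\kappa\Spd K$.

\begin{itemize}
\item[(S1)] $D(-)$ is a six-functor formalism with excision for the Berkovich topology. Proper maps have $f_!=f_*$, and smooth maps of dimension $e$ have $f^!=f^*[2e]$. For $H$ locally profinite, $D(*/H)$ consists of complexes of smooth solid representations \cite[Thms.~1.2.5, 1.3.2]{ABLRS}.

\item[(S2)] The de Rham stack of a smooth partially proper rigid space is its quotient by the overconvergent diagonal. Thus an object has an underlying complex of $\OO$-modules with connection. Restriction to a closed subset is passage to germs, and for smooth $f$ the functor $f_!$ is computed by the relative de Rham complex with compact supports \cite{ABLRS,RC}.

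\item[(S3)] Berkovich motives \cite{Sch1} have realisations in $D(-)$ and in \'etale sheaves which commute with $\otimes$, $f^*$ and $f_!$; see \cite{Aok} and \cite[\S2]{Sch2}. They therefore preserve dualisable objects, traces, and suave (that is, universally locally acyclic) objects. Suaveness is stable under base change and smooth pullback. If $A$ is $f$-suave, there is an object $A^\vee$ with $\ul{\Hom}(A,f^!B)=A^\vee\otimes f^*B$ naturally in $B$ \cite[\S\S4.4--4.5]{HM}.

\item[(S4)] The rational cohomological motive of a smooth quasi-compact separated rigid space over $\kappa(\!(x)\!)$ lies in the thick subcategory generated by objects $g_*M$. Here $g$ is given by a finite extension $\kappa'(\!(x')\!)$, and $M$ is the pullback of a dualisable motive over $\kappa'$ \cite[\S2.5]{Ayo}, \cite[\S\S10--11]{Sch1}.
\end{itemize}

\subsection{Bundles on the Fargues--Fontaine Curve}
Let $V=F^n$ and let $X=\bP(V)$ be the space of lines. Let $X_h$ be the complement of the subspaces $\bP(W)$ with $W\subset V$ of dimension less than $h$. Thus $X_1=X$, $X_n=\Omega=\Omega(V)$, $X_{n+1}=\emptyset$, and
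\[
S_h:=X_h\setminus X_{h+1}=\bigsqcup_{\dim W=h}\Omega(W).
\]
A point $\ell\in X$ defines a degree one modification $\sE_\ell\supset V\otimes\OO$ on the Fargues--Fontaine curve. On $S_h$ it is pointwise isomorphic to $\OO(1/h)\oplus\OO^{n-h}$. Put $D_h=\mathrm{End}(\OO(1/h))$.

The Drinfeld tower is the $D_n^\times$-torsor of isomorphisms $\sE_\ell\cong\OO(1/n)$ over $\Omega$ \cite[Lectures 23--24]{SW}. This fixes our model over $K$ and our normalisation of the actions. We write $\ul\rho$ for the sheaf associated with a representation $\rho$ and a torsor, so that $\ul\rho=\sV_\rho^\vee$ on $\Omega$. By Taylor's theorem, applied after extending scalars, the $\sV_\rho$ with $\rho$ irreducible are simple, are pairwise non-isomorphic, and have only scalar endomorphisms.

Let $U\subset V$ have dimension $a=n-h<n$. Let $P_U$ be its stabiliser, with unipotent radical $N_U=\Hom(V/U,U)$. Let $\bA_U\subset X_h$ be the complement of the rational hyperplanes containing $U$. It is a Stein space containing $\Omega$, and the projection
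\[
\phi_U\colon\bA_U\to\Omega(V/U)
\]
is a bundle of affine spaces.

Let $\sB$ be the space over $\kappa$ of extensions of $\OO(1/h)$ by $U\otimes\OO=\OO^a$. It has an action of $L=G_a\times D_h^\times$. Let $\sY=\sY_{a,h}\subset\sB$ be the open subspace where the extension is stable. It carries a $D_n^\times$-torsor $\widetilde\sY$. For a complex $\rho$ of smooth representations of $D_n^\times$, put
\[
c_a(\rho)=R\Gamma_c(\sY_K,\ul\rho)[a]\otimes\delta_a^{1/2}\in D(*/L).
\]

\begin{lemma}\label{lem:square}
The quotient $\bA_U/N_U\to\Omega(V/U)$ is the bundle with fibre $\sB$ associated with the Drinfeld tower over $\Omega(V/U)$. The subspace $\Omega/N_U$ corresponds to $\sY$. Consequently
\begin{equation}\label{eq:fibre}
(\phi_{U,!}\,\ul\rho)_{N_U}[a]\otimes\delta_a^{-1/2}\cong\ul{c_a(\rho)} .
\end{equation}
\end{lemma}

\begin{proof}
A point $\ell$ above $\bar\ell$ gives an extension $0\to U\otimes\OO\to\sE_\ell\to\sE_{\bar\ell}\to0$. Conversely, let $\sE$ be any such extension. The preimage in $\sE$ of $(V/U)\otimes\OO$ is an extension of trivial bundles. As v-sheaves, $H^1(\OO)=0$ and $H^0(\OO)=F$. So the isomorphisms of this extension with $V\otimes\OO$ form an $N_U$-torsor, and each identifies $\sE$ with a unique $\sE_\ell$.

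Formula \eqref{eq:fibre} follows by base change, because the Levi subgroup acts on $C_c^\infty(N_U)_{N_U}$ by $\delta_a$.
\end{proof}

Let $Q$ be the stabiliser of a subspace $W$ of dimension $h$. Then $S_h/G=\Omega(W)/Q$ maps to $*/L$, through the action on $V/W$ and the Drinfeld tower over $\Omega(W)$.

\begin{prop}\label{prop:FS}
Let $\rho$ be irreducible, and let $A\in D(X/G)$ be the extension of $\ul\rho$ by zero.
\begin{enumerate}
\item $A$ is suave over $K$.
\item Let $0<a<n$ and let $\iota\colon S_h\to X_h$ be the inclusion. There is a morphism
\[
\iota_*\ul{R\Gamma_c(\sY_K,\ul\rho)}\to A|_{X_h}
\]
in $D(X_h/G)$ which becomes an isomorphism under $(\phi_{U,!}(-))_{N_U}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A_0$ be the motive on $\Bun_n$, with coefficients in $K$, obtained by extending $\rho$ by zero from $*/D_n^\times$. Then $A$ is the realisation of its pullback along $X/G\to\Bun_{n,K}$. This map is cohomologically smooth \cite[Prop.~2.6]{Sch2}, and $A_0$ is suave because its stalks are admissible \cite[Thm.~3.1(v)]{Sch2}. This proves (1). These references work over $\bar\kappa$, but the properties we use can be checked after that base change.

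For (2), restrict to the open substack of generisations of $\OO(1/h)\oplus\OO^a$, and let $\iota_0$ be its closed stratum. Motives on this stratum are equivalent to motives on $*/L$, and $\sB/L\to\Bun_n$ is cohomologically smooth \cite[Thm.~3.1(o),(ii)]{Sch2}. The preimage of the stratum is the zero section $e$. Hence the counit $\iota_{0,*}\iota_0^!A_0\to A_0$ pulls back to $e_*e^!A_1\to A_1$, where $A_1$ is the extension by zero of $\ul\rho$ from $\sY$.

This map induces an isomorphism on $R\Gamma_c(\sB,-)$. Indeed, the cone is the cohomology of the spatial diamond $\sB\setminus0$ with compact supports at one end only, which vanishes by \cite[Thm.~IV.5.3]{FS} and \cite[\S2]{Sch2}. In particular $\iota_0^!A_0=R\Gamma_c(\sY,\ul\rho)$. Now pull the counit back to $X_h/G$, take its realisation, and apply Lemma \ref{lem:square}.
\end{proof}

\subsection{Equivariant $\sD$-Modules}
We write $\sC(X/G)$ for the abelian category of coadmissible $G$-equivariant $\sD$-modules \cite{Ard1}. The affinoid and Stein open subsets considered below always lie in the complement of some rational hyperplane.

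If $O$ is affinoid and $H\subset G$ is a small compact open subgroup, then $\sF(O)=\varprojlim\sF_r$ is a coadmissible module over
\[
\wideparen\sD(O,H)=\varprojlim_r\ \sD_r(O)\rtimes_{H_r}H .
\]
Here the $\sD_r(O)$ are Banach completions of $\sD(O)$. The $H_r$ form a basis of open normal subgroups, and $\gamma\in H_r$ is identified with $\exp(\log\gamma)\in\sD_r(O)$. In a Stein exhaustion the restriction maps have dense image. By the Mittag-Leffler theorem, sections over a Stein open subset $O$ are therefore exact in $\sF$, and vanish only if $\sF|_O=0$.

\begin{prop}\label{prop:BB}
Let $I$ be the kernel of $U(\mathfrak{gl}_n)\to\sD(X)$. Then $\Gamma(X,-)$ is an equivalence from $\sC(X/G)$ to the coadmissible $D(G,K)$-modules killed by $I$.
\end{prop}

\begin{proof}
Ardakov proves this for the full flag variety \cite[\S\S5--6]{Ard1}. He deduces it from the following statement on the smooth formal model, which we must check for $\bP^{n-1}$: the ring $\Gamma(\sD_r)$ is the corresponding Banach completion of $U(\mathfrak{gl}_n)/I$, and coherent $\sD_r$-modules are acyclic and globally generated.

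By the Euler sequence, $\Sym\mathcal T$ is acyclic over $\OO_K$ and $\Sym\mathfrak{gl}_n\to\Gamma(\Sym\mathcal T)$ is onto. This computes $\Gamma(\sD_r)$ and shows that $\sD_r$ is acyclic. By the algebraic Beilinson--Bernstein theorem for dominant twists,
\begin{equation}\label{eq:summand}
\sD\otimes\OO(-m)\ \text{is a direct summand of a finite free $\sD$-module for all }m\ge0 .
\end{equation}
Every coherent $\sD_r$-module is a quotient of a finite sum of modules $\sD_r\otimes\OO(-m)$. It therefore has a resolution by finite free modules, which gives the remaining assertions.
\end{proof}

Let $W$, $h$ and $Q$ be as above. We use three results of \cite{Ard2}.

\begin{itemize}
\item[(D1)] There is an exact direct image $i_+\colon\sC(\bP(W)/Q)\to\sC(X/Q)$. In affine coordinates with normal derivations $\partial=(\partial_1,\dots,\partial_{n-h})$, we have $(i_+\sE)(O)=\wideparen{K[\partial]}\hot\sE(O\cap\bP(W))$. Here $\wideparen{K[\partial]}$ is the ring of entire power series.

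\item[(D2)] There is an exact functor $\ind\colon\sC(X/Q)\to\sC(X/G)$ such that, for every small $H$,
\[
(\ind\sE)(O)=\bigoplus_{g\in H\backslash G/Q}\wideparen\sD(O,H)\hot_{\wideparen\sD(O,H\cap gQg^{-1})}(g_*\sE)(O).
\]

\item[(D3)] Both functors commute with restriction to $X_h$. There, $\ind\circ\,i_+$ is an equivalence from $\sC(\Omega(W)/Q)$ to the objects of $\sC(X_h/G)$ which vanish on $X_{h+1}$.
\end{itemize}

Statement (D3) combines the Kashiwara and induction equivalences. These apply because $Q$ is cocompact and distinct translates of $\Omega(W)$ are disjoint. The induction equivalence is stated for quasi-compact irreducible subvarieties, but its inverse, the sheaf of sections supported on $\Omega(W)$, is local. It therefore suffices to apply it with the group $\GL_n(\OO_F)$ to the complements of the tubes around $X\setminus X_h$. These meet $\Omega(W)$ in connected affinoids.

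\section{Induction and Jacquet Functors}

\subsection{Induction}

\begin{defn}\label{def:times}
For $\sF\in\sC(\bP(W)/\GL(W))$ and an admissible smooth representation $\tau$ of $\GL(V/W)$, put
\[
\sF\times\tau=\ind\,i_+\bigl(\sF\hot\tau'\otimes\delta_h^{-1/2}\bigr)\in\sC(X/G).
\]
The unipotent radical of $Q$ acts trivially on the module in brackets.
\end{defn}

The following description reduces questions about induced modules to a single translate of $\bP(W)$.

\begin{lemma}\label{lem:sheaf}
Let $\sE\in\sC(X/Q)$ and let $O$ be affinoid or Stein. Then $(\ind\sE)(O)'$ is the space of global sections of a sheaf of right $\sD(O)$-modules on $G/Q$, natural in $O$ and $\sE$, whose stalk at $g$ is $(g_*\sE)(O)'$. Its sections are the families $(v_g)$ such that, for each $g$,
\[
v_{\gamma g}=\gamma\exp(-\log\gamma)v_g\quad\text{for all $\gamma\in G$ close to $1$.}
\]
\end{lemma}

\begin{proof}
The Stein case follows from the affinoid case by a direct limit. As $H$ varies, the decompositions in (D2) make the dual a module over $C^\infty(G/Q)$, hence the sections of a sheaf. Its stalk at $g$ is the direct limit, over $H$ and $r$, of the duals of the level $r$ parts of the summands containing $g$.

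The pairs $(H_r,r)$ are cofinal. For such a pair both crossed products equal $\sD_r(O)$, so the level $r$ part is $(g_*\sE)_r$. This gives the stalk. Replacing the representative $g$ by $\gamma g$, with $\gamma\in H_r$, gives the displayed relation.
\end{proof}

\begin{lemma}\label{lem:push}
Suppose that $\sF$ is the direct image of a vector bundle $\sV$ on $\Omega(W)$. Then $\sF\times\tau$ is the direct image of its restriction to $X_h$.
\end{lemma}

\begin{proof}
Let $O$ be affinoid and choose a countable admissible affinoid covering of $O\cap X_h$. We show that the \v Cech complex of $\sF\times\tau$, augmented by its sections over $O$, is exact. By duality and Lemma \ref{lem:sheaf}, it suffices to do this for each translate of $i_+(\sF\hot\tau')$.

By (D1), the complex for the trivial translate is the completed tensor product of $\wideparen{K[\partial]}\hot\tau'$ with an augmented \v Cech complex of $\sV$ on $O\cap\Omega(W)$. This space is quasi-Stein, so the complex is exact. The other translates are treated in the same way.
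\end{proof}

\subsection{Jacquet Functors}
Let $\dim U=a$ with $0\le a<n$. For $\sF\in\sC(X/G)$, let $\DR_U(\sF)$ be the global sections over $\bA_U$ of the relative de Rham complex $\sF\otimes\Omega^\bullet_{\phi_U}$, placed in degrees $-a,\dots,0$.

The Lie algebra of $N_U\rtimes\GL(U)$ acts by vertical vector fields, so its action is null-homotopic by Cartan's formula. On each Banach piece a small open subgroup acts by exponentials, hence by maps homotopic to the identity. Thus $N_U\rtimes\GL(U)$ acts smoothly on the cohomology of $\DR_U(\sF)'$.

\begin{defn}
Put $t_a^i(\sF)=H^i(\DR_U(\sF)')_{N_U}\otimes\delta_a^{-1/2}$.
\end{defn}

This is a solid $\OO(\Omega(V/U))$-module with a compatible action of $G_a\times G_{n-a}$. It depends only on $\sF|_{X_{n-a}}$, and $t_0^0(\sF)=\sF(\Omega)'$. Coinvariants are exact on smooth representations of $N_U$, so $t_a^\bullet$ is a contravariant $\delta$-functor. In particular, $t_a^0$ takes surjections to injections.

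\begin{prop}\label{prop:ind}
Let $b=\dim V/W$. Then $t_a^i(\sF\times\tau)=0$ for $a<b$. For $a\ge b$ there is an isomorphism, natural in $\sF$,
\[
t_a^i(\sF\times\tau)\cong t_{a-b}^i(\sF)\times\tau,
\]
where the right side is induced from $G_{a-b}\times G_b$ to $G_a$. Moreover, for any $\sE\in\sC(\Omega(W)/Q)$, the space $t_b^0(\ind i_+\sE)$ is a twist of $\sE(\Omega(W))'$.
\end{prop}

\begin{proof}
Consider any module $\ind i_+\sE$. By Lemma \ref{lem:sheaf}, $H^i(\DR_U(\ind i_+\sE)')$ is the space of sections of a $P_U$-equivariant sheaf on the Grassmannian $G/Q$. A subspace $\bP(W_1)$ meets $\bA_U$ only if $W_1+U=V$, so all other stalks vanish. There are no such $W_1$ if $a<b$. Otherwise they form a single open orbit of $N_U\rtimes\GL(U)$, and we may assume that it contains $W$.

We have $\bA_U\cap\bP(W)=\bA_{U\cap W}$, and we can choose the normal derivations to be vertical. Their Koszul complex on $\wideparen{K[\partial]}$ is a split resolution of $K$. By (D1), the stalk at $W$ is therefore $H^i(\DR_{U\cap W}(\sE)')$. The space of sections is the smooth compact induction of this stalk to $N_U\rtimes\GL(U)$.

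Its $N_U$-coinvariants are computed as for the open orbit in the geometric lemma. One takes coinvariants of the stalk under $N_U\cap Q=N_{U\cap W}$, twists by the modulus of $N_U/(N_U\cap Q)=\Hom(V/U,V/W)$, and induces from the stabiliser of $U\cap W$ to $\GL(U)$. The normalisations absorb the modulus, and all the assertions follow.
\end{proof}

\begin{cor}\label{cor:nak}
Suppose that $\sF\in\sC(X/G)$ vanishes on $X_h$ and that $t_a^0(\sF)=0$ for all $a>n-h$. Then $\sF=0$.
\end{cor}

\begin{proof}
Otherwise let $h'<h$ be maximal with $\sF|_{X_{h'}}\ne0$. By (D3) this restriction is $\ind i_+\sE$, with $\sE$ a non-zero module on a Stein space. Then $t^0_{n-h'}(\sF)\neq0$ by Proposition \ref{prop:ind}.
\end{proof}

\section{The Cohomology of Extension Spaces}

In this section we prove Theorem D. Fix $\rho=\rho[1,s]$ and $n=a+h$ with $a,h>0$. The word \emph{cuspidal} refers to the action of $G_a$.

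\subsection{Geometry}
The determinant gives a map $\widetilde\sY\to F^\times$. It shows that twisting $\rho$ by $\chi\circ\Nrd$ twists $c_a(\rho)$ by $(\chi\circ\det)\boxtimes(\chi\circ\Nrd)$.

The space of sections of $\OO(1/n)$ is $\Spd\kappa[\![x]\!]$, and $\varpi$ acts on it by $x\mapsto x^{q^n}$ \cite[Prop.~II.2.5]{FS}. The image of the first basis vector $e_1\in F^a$ therefore defines a $D_n^\times$-equivariant map
\[
x\colon\widetilde\sY\to\Spd\kappa(\!(x)\!).
\]
It is invariant under $D_h^\times$ and under the stabiliser $P_1\subset G_a$ of $e_1$.

\begin{lemma}\label{lem:geom}\leavevmode
\begin{enumerate}
\item For $0<b<a$ we have $r_b\,c_a(\rho)\cong c_{a-b}(c_b(\rho))$.
\item $\sY_K$ is the quotient of a Stein open subset of $\bA^a$ by a group of translations isomorphic to $F^{ah}$. The group $G_a$ acts properly and cocompactly on $\sY_K$.
\item For $H\subset D_h^\times$ compact open, $\widetilde\sY/H$ is the diamond of a smooth separated rigid space over $\kappa(\!(x)\!)$.
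\end{enumerate}
\end{lemma}

\begin{proof}
The quotient of $\OO(1/n)$ by a subbundle $\OO^b$ has degree one and positive slopes, so it is locally $\OO(1/(n-b))$.

(1) Let $N\subset G_a$ be the unipotent radical defining $r_b$. As in Lemma \ref{lem:square}, $\sY_{a,h}/N$ classifies a point $\sE_1$ of $\sY_{a-b,h}$ together with a stable extension of $\sE_1$ by $\OO^b$. It is thus the bundle over $\sY_{a-b,h}$ with fibre $\sY_{b,n-b}$ associated with $\widetilde\sY_{a-b,h}$. Apply base change.

(2) Choose a $K$-point of $\Omega(F^h)$, and let $\Lambda\subset K$ be the $F$-span of its coordinates. Lemma \ref{lem:square} gives $\sB_K=\bA^a/\Lambda^a$. The preimage of $\sY_K$ is a fibre of $\Omega\to\Omega(F^h)$, hence is Stein. It consists of those $y$ for which $\mu\mapsto\mathrm{dist}(\mu(y),\Lambda)$ is a norm on $(F^a)^*$. This defines a proper equivariant map from $\sY_K$ to the space of norms, on which $G_a$ acts properly and cocompactly.

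(3) The space $\widetilde\sY/D_h^\times$ classifies embeddings of $\OO^a$ as a subbundle of $\OO(1/n)$. It is open in the locus $x_1\neq0$ of $\Spd\kappa[\![x_1,\dots,x_a]\!]$, which is an open polydisc over $\kappa(\!(x_1)\!)$. The space $\widetilde\sY/H$ is separated and \'etale over it.
\end{proof}

The next argument is of the kind used by Fargues and Mieda in $\ell$-adic cohomology; see \cite{Mie}.

\begin{lemma}\label{lem:degrees}
We have $H^i(c_a(\rho))=0$ for $i<0$, and its cuspidal part vanishes for $i>1$.
\end{lemma}

\begin{proof}
The first assertion follows from the Stein property in Lemma \ref{lem:geom}(2), since coinvariants under $\Lambda^a$ are exact. The same description shows that the dualising complex of $\sY_K$ is $\chi[2a]$, for a character $\chi$ of $G_a$.

Let $\sigma$ be an irreducible cuspidal representation. Then
\begin{align*}
R\Hom_{G_a}(R\Gamma_c(\sY_K,\ul\rho),\sigma)
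&=R\Gamma(\sY_K/G_a,\ul\rho^\vee\otimes\sigma\chi)[2a]\\
&=\bigl(R\Gamma_c(\sY_K,\ul\rho^\vee)\otimes\sigma\chi\bigr)_{hG_a}[2a].
\end{align*}
For the second equality, take a locally finite $G_a$-stable covering by compact sets with finitely many orbits. The stabilisers are compact, so both sides are computed by the same finite \v Cech complex.

The representation $\sigma$ is projective over $\ker\nu$, and $G_a/\ker\nu\cong\bZ$. So the group homology contributes only in degrees $-1$ and $0$. By the first assertion for $\rho^\vee$, the right side lies in degrees at least $-a-1$.

Let $b$ be the highest degree in which $H_c^b(\sY_K,\ul\rho)$ has a non-zero cuspidal part. By Lemma \ref{lem:cech}(1) below, whose proof is independent of this one, that part has an irreducible quotient $\sigma$. For this $\sigma$ the left side is non-zero in degree $-b$. Hence $b\le a+1$.
\end{proof}

\subsection{Unipotent Twists}
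Let $\bD=(\Spd\kappa(\!(x)\!))_K$. It is the inverse limit of punctured open discs under $x\mapsto x^p$, so its de Rham cohomology is $K\oplus K\,dx/x$. The group $D_n^\times$ acts on $H^1$ by a character $\eta^{-1}$ with $\eta(\varpi)=q^{\pm n}$. We write $\eta=\eta_0\circ\Nrd$, and use the letter $\eta$ also for the character $\eta_0\circ\Nrd$ of $D_h^\times$.

Since $\eta$ is non-trivial on the centre, $H^\bullet(D_n^\times,\eta)=0$. Hence $dx/x$ defines a $D_n^\times$-equivariant extension
\[
0\to\eta\to\Log_1\to1\to0
\]
on $\bD$. The sheaf $\Log_m=\Sym^m\Log_1$ has graded pieces $1,\eta,\dots,\eta^m$, from top to bottom. Its underlying connection is $(\OO[\lambda]/\lambda^{m+1},\,d+\lambda\,dx/x)$. Multiplication by $\lambda$ is an equivariant map $\Log_m\to\Log_m\otimes\eta^{-1}$, and $\lambda^m$ is the composite
\begin{equation}\label{eq:log}
\Log_m\twoheadrightarrow1\hookrightarrow\Log_m\otimes\eta^{-m}.
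\end{equation}
Through $x$, we regard these as $P_1\times D_h^\times$-equivariant sheaves on $\sY_K$. Fix a prime $\ell\ne p$ and an isomorphism $\overline K\cong\overline\bQ_\ell$.

\begin{lemma}\label{lem:cech}
Let $H\subset D_h^\times$ be a compact open normal subgroup.
\begin{enumerate}
\item Each $H^i(c_a(\rho))^H$ is an ordinary smooth representation, whose cuspidal part has finite length. The alternating sum of these cuspidal parts agrees with its analogue in geometric $\ell$-adic cohomology.
\item For some $m\geq1$, the composite \eqref{eq:log} induces zero on $H_c^\bullet(\sY_K,\ul\rho\otimes-)^H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diamond $\sB\setminus0$ is spatial and $(\sB\setminus0)_K/\varpi^\bZ$ is proper. A power of $\varpi$ acts on $\sB\setminus0$ as a power of Frobenius, hence trivially on its topological space \cite[\S II.3]{FS}. By Lemma \ref{lem:geom}(2), there is therefore a quasi-compact open subspace of $\sY$, stable under $F^\times\GL_a(\OO_F)\times D_h^\times$, whose translates cover $\sY$ and each meet only finitely many others.

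The translates are indexed by $G_a/F^\times\GL_a(\OO_F)$, on which $P_1$ acts transitively. So $P_1$ has finitely many orbits on the simplices $\sigma$ of the nerve. The stabiliser $L_\sigma\subset L$ of a simplex is open, contains the centre, and is compact modulo the centre. The corresponding intersection $Y_\sigma$ is closed in the Berkovich topology. We obtain a \v Cech spectral sequence with finitely many columns,
\[
\bigoplus_\sigma H_c^\bullet(Y_{\sigma,K},\ul\rho\otimes\Log_m)^H\Longrightarrow H_c^\bullet(\sY_K,\ul\rho\otimes\Log_m)^H .
\]
Let $Z_\sigma\subset\widetilde\sY/H$ be the part of the preimage of $Y_\sigma$ where the determinant is a unit. It is a smooth quasi-compact rigid space over $\kappa(\!(x)\!)$. The term indexed by $\sigma$ is
\[
\bigl(H_c^\bullet(Z_{\sigma,K},\Log_m)\otimes\rho\bigr)^{\OO_{D_n}^\times}.
\]

(1) Take $m=0$. By (S4), the compactly supported motive of $Z_\sigma$ over $\kappa$ is dualisable, since this holds for a punctured disc. Hence each term is finite dimensional. By (S3), every automorphism of $Z_\sigma$ over $\kappa$ has the same rational trace in both realisations. The terms therefore have the same virtual characters of $L_\sigma$ in both theories.

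The cuspidal part of the compact induction from $L_\sigma$ to $L$ of a finite dimensional representation has finite length. Its class depends only on the character of that representation. This proves (1).

(2) Consider the objects $B\in D(\bD)$ for which some power of $\lambda$, independent of $m$, kills $H_c^\bullet(\bD,B\otimes\Log_m)$. They form a thick subcategory.

This subcategory contains the realisations of the generators in (S4). Indeed, on each component of the covering defined by $\kappa'(\!(x')\!)$, the class of $dx/x$ is a non-zero multiple of $dx'/x'$. The cohomology of $\Log_m$ there consists of the kernel and cokernel of $\lambda$ on a free $K[\lambda]/\lambda^{m+1}$-module, so it is killed by $\lambda$.

Thus a fixed power of $\lambda$ kills the term indexed by $\sigma$, for all $m$. There are finitely many $P_1$-orbits and finitely many columns, so a fixed power $\lambda^e$ kills the abutment for all $m$. Take $m=e$.
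\end{proof}

\subsection{The Euler Characteristic}
Let $H_\ell(\rho)=R\Gamma_c(\Omega_{\mathbb C_p},\ul\rho)[n-1]$ denote $\ell$-adic cohomology. By Harris--Taylor \cite{HT}, Boyer \cite{Boy} and the isomorphism of the two towers (see \cite[\S4.1]{Dat}),
\begin{equation}\label{eq:boyer}
H^i_\ell(\rho[1,s])=\pi_i^{\oplus d}\quad(0\le i<s),
\end{equation}
and the other groups vanish. Here $\pi_i$ is the irreducible representation whose words are the shuffles of $(1,\dots,i)$ and $(s,s-1,\dots,i+2)$, followed by $i+1$. Conventions in the literature differ by contragredients. Ours is fixed by the case of characters $\rho$, which is \cite{SS}.

\begin{lemma}\label{lem:euler}
The cuspidal part of $\sum_i(-1)^i[H^i(c_a(\rho))]$ is $[E_{1,0}]-[E_{1,1}]$ if $a=d$, and is zero otherwise.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cech}(1) we may compute $\ell$-adically. The $\ell$-adic form of \eqref{eq:fibre} gives $r_aH_\ell(\rho)=H_\ell(c_a(\rho))$.

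Let $\sigma$ be irreducible cuspidal, and let $\rho'$ be an irreducible representation of $D_h^\times$ whose segment is built on $G_{d'}$. By \eqref{eq:boyer}, $\JL(\rho')$ occurs in $H_\ell(\rho'')$ only if $\rho''=\rho'$, and then only in degree $0$, with multiplicity $d'$. So the virtual multiplicity of $\sigma\boxtimes\rho'$ in $c_a(\rho)$ is $1/d'$ times that of $\sigma\boxtimes\JL(\rho')$ in $r_aH_\ell(\rho)$.

Inspecting words, the only such constituents of the $r_a\pi_i$ have $a=d$. They are $\pi\nu^s\boxtimes\St[1,s-1]$ for $i=0$, and $\pi\nu\boxtimes\St[2,s]$ for $i=1$. Each occurs once and has $d'=d$.
\end{proof}

\subsection{Proof of Theorem D}
We use induction on $a$, for all $n$ and $\rho$ at once, and work over $\overline K$.

\emph{The non-cuspidal part.} By Lemma \ref{lem:geom}(1) and induction, all proper Jacquet modules of $c_a(\rho)$ vanish unless $a=jd$ with $j\ge2$. In that case they show that the non-cuspidal part has cuspidal support in the twists of $\pi$.

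The complex $c_d(\rho)$ is the direct sum of its two cohomology groups, as their central characters differ. Thus $c_d$ removes the upper end of the segment in degree $0$ and the lower end in degree $1$. Iterating, the Jacquet module of $H^i(c_a(\rho))$ for $G_d^j$ is the sum of the shuffles of $(1,\dots,i)$ and $(s,\dots,s-j+i+1)$, each taken once and tensored with $\rho[i+1,s-j+i]$. This is the Jacquet module of $E_{j,i}$. Hence the non-cuspidal part of $H^i(c_a(\rho))$ is $E_{j,i}$.

\emph{The cuspidal part.} By Lemmas \ref{lem:degrees} and \ref{lem:euler}, it remains to show that no cuspidal representation occurs in both $H^0$ and $H^1$. Let $H\subset D_h^\times$ be any sufficiently small compact open normal subgroup. For an equivariant sheaf $B$ on $\bD$, let $w^i(B)$ be the Whittaker coinvariants of
\[
H_c^{a+i}(\sY_K,\ul\rho\otimes B)^H
\]
with respect to the upper unitriangular subgroup of $P_1$. This is a cohomological functor with values in representations of $D_h^\times$. Put $w^i=w^i(1)$, so that $w^i(\eta^l)=w^i\otimes\eta^l$. Cuspidal representations are generic, so it suffices to show that $w^0$ and $w^1$ have no common constituent.

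The representation $E_{j,i}$ is generic only for $i\le1$. By the first part and Lemmas \ref{lem:degrees}--\ref{lem:euler}, the $w^i$ are finite dimensional and vanish for $i\ne0,1$. Moreover
\begin{equation}\label{eq:whit}
[w^0]-[w^1]=0\qquad\text{or}\qquad[w^0]-[w^1]=[y_0]-[y_0\otimes\nu]
\end{equation}
with $y_0$ irreducible, because $\rho[2,s-j+1]=\rho[1,s-j]\otimes\nu$.

Take $m$ as in Lemma \ref{lem:cech}(2). As $w^{-1}=0$, the map $w^0\to w^0(\Log_m\otimes\eta^{-m})$ is injective. So $w^0(\Log_m)\to w^0$ is zero, and $w^0$ embeds in $w^1(\ker(\Log_m\to1))$. Therefore:
\begin{itemize}
\item[(a)] every constituent of $w^0$ is $y\otimes\eta^l$, with $l\ge1$ and $y$ a constituent of $w^1$.
\end{itemize}
As $w^2=0$, the map $w^1(\Log_m)\to w^1$ is onto. So $w^1\to w^1(\Log_m\otimes\eta^{-m})$ is zero, and $w^1$ is a quotient of $w^0((\Log_m\otimes\eta^{-m})/1)$. Therefore:
\begin{itemize}
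\item[(b)] every constituent of $w^1$ is $y\otimes\eta^{-l}$, with $l\ge1$ and $y$ a constituent of $w^0$.
\end{itemize}

Define the \emph{weight} of an irreducible representation of $D_h^\times$ to be the $p$-adic valuation of the scalar by which $\varpi$ acts, rescaled so that $\eta$ has weight $1$. Then $\nu$ has weight $\pm1$. Suppose that $w^0\oplus w^1\neq0$. By (b) its highest weight occurs only in $w^0$, and by (a) its lowest weight occurs only in $w^1$. Neither cancels in \eqref{eq:whit}, so they are the weights of $y_0$ and $y_0\otimes\nu$, and they differ by $1$.

Now (a) forces all constituents of $w^0$ to have the highest weight, and (b) forces all those of $w^1$ to have the lowest. Hence $w^0$ and $w^1$ have no constituent in common. \qed

\section{The Drinfeld Tower}

Throughout this section $\rho=\rho[1,s]$, and $A$ is as in Proposition \ref{prop:FS}. The action of $G$ on the tower is continuous \cite[\S7.2]{Tay}. Hence $\sV_\rho\in\sC(\Omega/G)$, and $\Pi(\rho)$ is a locally analytic representation of compact type. By Serre duality,
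\[
\Pi(\rho)[1-n]=R\Gamma_c(\Omega,\omega\otimes\ul\rho)=R\Gamma(X,\omega\otimes A).
\]

\subsection{Coadmissibility}

\begin{prop}\label{prop:adm}
The representation $\Pi(\rho)$ is admissible.
\end{prop}

\begin{proof}
Choose an exhaustion of $\Omega$ by $\GL_n(\OO_F)$-stable affinoids $O_i$, with interiors $\Omega_i$. We arrange that $\Pi(\rho)=\varinjlim B_i$, where the Banach spaces $B_i=\sV_\rho(O_i)'$ have compact injective transition maps. Let $\bH$ be a rigid analytic principal congruence subgroup and let $H=\bH(F)$.

We claim that the vectors whose orbit maps extend to overconvergent functions on $\bH$ all lie in one $B_i$. Put $T=(H\backslash\GL_n^{\mathrm{an}})\times X$. The map $(\act,\pr)\colon T\to(H\backslash X)\times X$ is smooth, so $\act^*A$ is $\pr$-suave by Proposition \ref{prop:FS}(1). Let $A^\vee$ be its dual as in (S3). For closed $T'\subset T$ and $B\in D(X)$,
\[
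\Hom\bigl(\pr_!(\act^*A|_{T'}),B\bigr)=H^0_{T'}(T,A^\vee\otimes\pr^*B).
\]
Take $T_1=(H\backslash H)\times X$ and $T_2=(H\backslash\bH)\times X$, and put $A_\bH=\pr_!(\act^*A|_{T_2})$. Restriction to $T_1$ gives a map $A_\bH\to A$. Since $T_1$ lies in the interior $T_2^\circ$ of $T_2$, the induced map factors as
\[
\Hom(A,B)\to H_c^0(T_2^\circ,A^\vee\otimes\pr^*B)\to\Hom(A_\bH,B).
\]
The middle term commutes with direct limits in $B$. The restrictions $A_i$ of $A$ to $X\setminus\Omega_i$ have direct limit zero. So the composite $A_\bH\to A\to A_i$ vanishes for some $i$.

Now apply $H^{n-1}(X,\omega\otimes-)$. After the change of variables $(g,x)\mapsto(g,gx)$, (S2) identifies the first term with the horizontal $H$-invariant elements of $\OO^\dagger(\bH)\hot\Pi(\rho)$. These include the overconvergent orbit maps, and the map to $\Pi(\rho)$ is evaluation at $1$. The kernel of $\Pi(\rho)\to H^{n-1}(X,\omega\otimes A_i)$ comes from $H_c^{n-1}(\Omega_i,\omega\otimes\ul\rho)$, so it lies in $B_i$. This proves the claim.

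Applying the claim to a smaller group, we see that the space $E$ of $\bH$-analytic vectors lies in some $B_i$. It is the union of the Banach spaces $C^{\mathrm{an}}(\bH,B_j)^H$. Each of these is an $\bH$-analytic representation \cite[\S3.3]{Eme}, and maps continuously to $B_i$ by the closed graph theorem. Hence
\[
E=C^{\mathrm{an}}(\bH,B_i)^H=C^{\mathrm{an}}(\bH,B_{i+1})^H .
\]
So composition with $u\colon B_i\to B_{i+1}$ is a closed embedding of $E$ in $C^{\mathrm{an}}(\bH,B_{i+1})$. This remains true when $u$ is replaced by a sufficiently close operator of finite rank. We obtain a closed embedding of $E$ in a finite sum of copies of $C^{\mathrm{an}}(\bH,K)$, equivariant for right translation. This is Emerton's criterion for admissibility \cite[Def.~6.1.1, Thm.~6.1.20]{Eme}.
\end{proof}

\begin{prop}\label{prop:J}
The direct image $\sJ(\rho)$ lies in $\sC(X/G)$.
\end{prop}

\begin{proof}
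By Propositions \ref{prop:BB} and \ref{prop:adm}, $M=\sV_\rho(\Omega)$ is the space of global sections of some $\sF\in\sC(X/G)$. There is a natural map $\alpha\colon\sF\to\sJ(\rho)$, which is bijective on global sections. By \eqref{eq:summand}, it is also bijective on global sections after twisting by $\OO(1)$.

Let $O$ be an affinoid in the chart $x_0\neq0$, with coordinates $z_i=x_i/x_0$. For $m\in M$ we have $z_im\in M$. The section $x_i\cdot m-x_0\cdot(z_im)$ of $\sF(1)$ is killed by $\alpha$, so it is zero. Hence the multiplication map $\OO(O)\hot M\to\sF(O)$ kills the images of the operators $z_i\otimes1-1\otimes z_i$.

These functions cut out $O\cap\Omega$ in the quasi-Stein space $O\times\Omega$. We therefore obtain a continuous map $\beta\colon\sV_\rho(O\cap\Omega)\to\sF(O)$ with $\alpha\beta=1$. The $\OO(O)$-span of $M$ is stable under $\sD(O)\rtimes H$, so it is dense in $\sF(O)$. Thus $\beta\alpha=1$ as well.
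\end{proof}

\subsection{Jacquet Modules and Residues}

\begin{prop}\label{prop:tJ}
For $0\le a<n$ we have $t_a^i\sJ(\rho)=0$ unless $a=jd$ and $0\le i\le j$. In that case
\[
t_{jd}^i\sJ(\rho)=\bigl(Z[1,i]\times\St[s-j+i+1,s]\bigr)\otimes\Pi(\rho[i+1,s-j+i]).
\]
Its equivariant $\OO(\Omega(V/U))$-linear endomorphisms are scalars.
\end{prop}

\begin{proof}
By Serre duality and (S2),
\[
\DR_U(\sJ(\rho))'=R\Gamma_c\bigl(\Omega(V/U),\omega\otimes\phi_{U,!}\,\ul\rho\bigr)[n-1].
\]
The formula now follows from \eqref{eq:fibre}, Theorem D, and Serre duality on $\Omega(V/U)$. The last assertion follows from Schur's lemma for the first factor and Taylor's theorem for the second.
\end{proof}

For $0<k<s$, put $\sN_k=\sJ(\rho[1,s-k])\times\St[s-k+1,s]$.

\begin{prop}\label{prop:res}
There is a morphism $\res_k\colon\sJ(\rho)\to\sN_k$ in $\sC(X/G)$ such that, for $k\le j<s$, the map
\[
t_{jd}^i(\sN_k)\to t_{jd}^i\sJ(\rho)
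\]
is non-zero for $0\le i\le j-k$ and is an isomorphism for $i=j-k$.
\end{prop}

\begin{proof}
\emph{Construction.} Put $a=kd$ and $h=n-a$. By Theorem D, the lowest cohomology group of $R\Gamma_c(\sY_K,\ul\rho)$ is $E=E_{k,0}\otimes\delta_a^{-1/2}$, in degree $a$. Proposition \ref{prop:FS}(2) thus gives a map $\iota_*\ul E[-a]\to A|_{X_h}$. For Stein $O\subset X_h$, applying $H_c^{n-1}(O,\omega\otimes-)$ gives
\begin{equation}\label{eq:res}
H_c^{h-1}(O\cap S_h,\ \omega^\dagger\otimes\ul E)\to\sJ(\rho)(O)',
\end{equation}
where $\omega^\dagger$ denotes germs along $S_h$ of top forms on $X$.

The source is $\sN_k(O)'$. Indeed, the map $S_h\to G/Q$ exhibits it as the sections of a sheaf on $G/Q$, with stalk $H_c^{h-1}(O\cap\Omega(W),\omega^\dagger\otimes\ul E)$ at $W$. The space of convergent germs in the normal coordinates is dual to $\wideparen{K[\partial]}$. So by Serre duality and (D1), this is the stalk given by Lemma \ref{lem:sheaf} for $\sN_k$. On any given section, an element $\gamma$ close to $1$ acts by $\exp(\log\gamma)$, so the germs of that section satisfy the relation in Lemma \ref{lem:sheaf}. We obtain a map of sheaves on $G/Q$ which is an isomorphism on stalks.

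Dualising \eqref{eq:res} gives continuous $\sD$-linear maps $\sJ(\rho)(O)\to\sN_k(O)$, compatible with restriction and with $G$. They define a morphism in $\sC(X_h/G)$, because for affinoids $O'\subset O\subset O''$ the sections over $O'$ are obtained by base change from those over $O''$. By Lemma \ref{lem:push}, this morphism extends uniquely to $X$. Taking $O=\bA_U$, Proposition \ref{prop:FS}(2) shows that it induces an isomorphism on $t^0_{kd}$. This settles the case $j=k$.

\emph{The case $j>k$.} Choose $U\subset U_1$ with $\dim U_1=jd$, and put $R=N_UN_{U_1}$. Then $\bA_U\subset\bA_{U_1}$. Define $\tilde t^{\,i}(\sF)$ in the same way as $t_{jd}^i(\sF)$, but with sections over $\bA_U$ and coinvariants under $R$. There is a natural map
\[
\tilde t^{\,i}(\sF)\to t_{jd}^i(\sF)_R .
\]
It is an isomorphism for $\sF=\sJ(\rho)$, since both open sets contain $\Omega$.

Filter the de Rham complex using $\bA_U\to\Omega(V/U)\to\Omega(V/U_1)$. This gives a natural spectral sequence converging to $\tilde t^{\,\bullet}(\sF)$. Up to a fixed twist, row $l$ of its second page is obtained from $t^l_{kd}(\sF)$ by taking the cohomology of the dual relative de Rham complex for $U_1/U\subset V/U$, followed by $N_{U_1/U}$-coinvariants.

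For $\sF=\sJ(\rho)$ the spectral sequence degenerates, because by Proposition \ref{prop:tJ} the centre of $\GL(U)$ acts on different rows by different characters. Row $0$ is a twist of
\[
\St[s-k+1,s]\otimes t^\bullet_{(j-k)d}\,\sJ(\rho[1,s-k]),
\]
which is non-zero in degrees $0,\dots,j-k$. For $\sF=\sN_k$ only row $0$ is non-zero, by Proposition \ref{prop:ind}, and $\res_k$ identifies the two rows $0$. So $\tilde t^{\,i}(\sN_k)\to\tilde t^{\,i}\sJ(\rho)$ is non-zero for $0\le i\le j-k$. It factors through $t^i_{jd}(\sN_k)_R$, so the map on $t^i_{jd}$ is non-zero too.

For $i=j-k$, Propositions \ref{prop:ind} and \ref{prop:tJ} identify both source and target with
\[
\bigl(Z[1,j-k]\times\St[s-k+1,s]\bigr)\otimes\Pi(\rho[j-k+1,s-k]).
\]
A non-zero endomorphism of this module is an isomorphism.
\end{proof}

\subsection{Main Theorem}

\begin{lemma}\label{lem:socle}
Let $\rho'$ and $\tau$ be irreducible smooth representations of $D_h^\times$ and $G_{n-h}$, where $1\le h\le n$. Suppose that $\sL\subset\sJ(\rho')\times\tau$ is non-zero and that $t_a^0(\sL)=0$ for all $a>n-h$. Then $\sL$ is contained in every non-zero subobject of $\sJ(\rho')\times\tau$. In particular, it is the unique simple subobject.
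\end{lemma}

\begin{proof}
The module $\sV_{\rho'}\hot\tau'$ is simple in $\sC(\Omega(W)/Q)$. Indeed, let $H\subset G_{n-h}$ be compact open. The $H$-invariants of a subobject form an equivariant subconnection of $\sV_{\rho'}\otimes(\tau^H)'$. By Taylor's theorem they equal $\sV_{\rho'}\otimes E$ for a subspace $E$. This subspace is stable under the Hecke algebra, so it is zero or everything. Now let $H$ shrink.

By (D3), the restriction of $\sJ(\rho')\times\tau$ to $X_h$ is simple. By Lemma \ref{lem:push}, every non-zero subobject $\sF$ has this same restriction. Thus $\sL/(\sL\cap\sF)$ vanishes on $X_h$. Its $t_a^0$ embeds in $t_a^0(\sL)$, so it is zero by Corollary \ref{cor:nak}.
\end{proof}

\begin{thm}\label{thm:main}
Let $\rho=\rho[1,s]$.
\begin{enumerate}
\item $\sJ(\rho)$ has a unique simple subobject $\sL(\rho)$. The map $t_a^i\sJ(\rho)\to t_a^i\sL(\rho)$ is an isomorphism if $a=id$, and its target is zero otherwise.
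\item $\sJ(\rho)$ is uniserial, with factors $\sL_0,\dots,\sL_{s-1}$ as in Theorem B.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on $s$. Let $0<k<s$. By (1) for $\rho[1,s-k]$ and Proposition \ref{prop:ind}, the map $t_a^i(\sN_k)\to t_a^i(\sL_k)$ is an isomorphism if $a=(k+i)d$, and its target is zero otherwise. By Lemma \ref{lem:socle}, $\sL_k$ is the unique simple subobject of $\sN_k$.

We construct subobjects $\sJ(\rho)=\sJ_{s-1}\supset\dots\supset\sJ_0$ with the following property.
\begin{itemize}
\item[$(*_k)$] The map $t_a^i\sJ(\rho)\to t_a^i(\sJ_k)$ is an isomorphism if $a=jd$ with $j-i\le k$, and its target is zero otherwise.
\end{itemize}
Proposition \ref{prop:tJ} gives $(*_{s-1})$. Suppose that $\sJ_k$ has been constructed and that $k>0$.

The restriction of $\res_k$ to $\sJ_k$ induces an isomorphism on $t^0_{kd}$, so its image is non-zero. This image is a quotient of $\sJ_k$, so by $(*_k)$ it has $t_a^0=0$ for $a>kd$. By Lemma \ref{lem:socle} the image is $\sL_k$. Define $\sJ_{k-1}$ by the exact sequence
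\[
0\to\sJ_{k-1}\to\sJ_k\to\sL_k\to0 .
\]
Consider the commutative square
\[
\begin{array}{ccc}
t_a^i(\sN_k)&\longrightarrow&t_a^i\sJ(\rho)\\
\downarrow&&\downarrow\\
t_a^i(\sL_k)&\longrightarrow&t_a^i(\sJ_k).
\end{array}
\]
If $a=(k+i)d$, the vertical maps are isomorphisms, and so is the top map by Proposition \ref{prop:res}. Hence the bottom map is an isomorphism. For all other $(a,i)$ its source is zero. The long exact sequence now gives $(*_{k-1})$.

By $(*_0)$ and Lemma \ref{lem:socle} with $h=n$, the module $\sJ_0$ is the unique simple subobject of $\sJ(\rho)$. This proves (1), and shows that the $\sJ_k$ form a composition series with the stated factors.

Put $\sJ_{-1}=0$. We claim that $\sJ_{k+1}/\sJ_{k-1}$ is a non-split extension for $0\le k\le s-2$. For $k=0$ this follows from (1). Suppose that $k>0$ and that the extension splits. The simple modules $\sL_k$ and $\sL_{k+1}$ have different supports, and $\sL_k$ is the only simple subobject of $\sN_k$. So $\res_k(\sJ_{k+1})=\sL_k$. The map
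\[
t^0_{(k+1)d}(\sN_k)\to t^0_{(k+1)d}\sJ(\rho)\cong t^0_{(k+1)d}(\sJ_{k+1})
\]
then factors through $t^0_{(k+1)d}(\sL_k)=0$, contradicting Proposition \ref{prop:res}.

Finally, descending induction on $k$ shows that $\sJ_k/\sJ_{k-1}$ is the only simple subobject of $\sJ(\rho)/\sJ_{k-1}$. Any other would map isomorphically onto the socle $\sJ_{k+1}/\sJ_k$ of $\sJ(\rho)/\sJ_k$, and would split the extension just considered. Hence $\sJ(\rho)$ is uniserial.
\end{proof}

\begin{proof}[Proof of Theorems A, B and C]
Closed subrepresentations of an admissible representation correspond, by taking annihilators, to coadmissible submodules of its dual \cite[\S6]{ST03}. Theorems A and B therefore follow from Propositions \ref{prop:BB}, \ref{prop:adm} and \ref{prop:J} and Theorem \ref{thm:main}.

For Theorem C, the module $\sL(\rho')\times\tau$ is simple by Theorem \ref{thm:main}(1), Proposition \ref{prop:ind} and Lemma \ref{lem:socle}. Its support determines $h$. By (D3), its restriction to $X_h$ determines $\sV_{\rho'}\hot\tau'$. This determines $\tau$, and it determines $\rho'$ by Taylor's theorem.
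\end{proof}

\begin{thebibliography}{99}
\bibitem{ABLRS} J.~Ansch\"utz, G.~Bosco, A.-C.~Le Bras, J.~E.~Rodr\'iguez Camargo, P.~Scholze, \emph{Analytic de Rham stacks of Fargues--Fontaine curves}, arXiv:2510.15196.
\bibitem{Aok} K.~Aoki, \emph{Berkovich $2$-motives and normed ring stacks}, arXiv:2603.01877.
\bibitem{Ard1} K.~Ardakov, \emph{Equivariant $\sD$-modules on rigid analytic spaces}, Ast\'erisque 423 (2021).
\bibitem{Ard2} K.~Ardakov, \emph{Induction equivalence for equivariant $\sD$-modules on rigid analytic spaces}, Represent. Theory 27 (2023).
\bibitem{AW} K.~Ardakov, S.~Wadsley, \emph{Global sections of equivariant line bundles on the $p$-adic upper half plane}, arXiv:2312.12395.
\bibitem{Ayo} J.~Ayoub, \emph{Motifs des vari\'et\'es analytiques rigides}, M\'em. Soc. Math. Fr. 140--141 (2015).
\bibitem{Bei} A.~Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289 (1987).
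\bibitem{Boy} P.~Boyer, \emph{Monodromie du faisceau pervers des cycles \'evanescents de quelques vari\'et\'es de Shimura simples}, Invent. Math. 177 (2009).
\bibitem{Dat} J.-F.~Dat, \emph{Th\'eorie de Lubin--Tate non-ab\'elienne et repr\'esentations elliptiques}, Invent. Math. 169 (2007).
\bibitem{DLB} G.~Dospinescu, A.-C.~Le Bras, \emph{Rev\^etements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique}, Ann. of Math. 186 (2017).
\bibitem{Eme} M.~Emerton, \emph{Locally analytic vectors in representations of locally $p$-adic analytic groups}, Mem. Amer. Math. Soc. 248 (2017).
\bibitem{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{HT} M.~Harris, R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151 (2001).
\bibitem{HM} C.~Heyer, L.~Mann, \emph{$6$-functor formalisms and smooth representations}, arXiv:2410.13038.
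\bibitem{LSW} Z.~Li, B.~Su, Z.~Wu, \emph{Bernstein--Zelevinsky duality for equivariant vector bundles on Drinfeld spaces}, arXiv:2611.23831.
\bibitem{Mie} Y.~Mieda, \emph{Zelevinsky involution and $\ell$-adic cohomology of the Rapoport--Zink tower}, preprint (2014).
\bibitem{Orl} S.~Orlik, \emph{Equivariant vector bundles on Drinfeld's upper half space}, Invent. Math. 172 (2008).
\bibitem{OS} S.~Orlik, M.~Strauch, \emph{On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).
\bibitem{PSS} D.~Patel, T.~Schmidt, M.~Strauch, \emph{Locally analytic representations of $\GL(2,L)$ via semistable models of $\bP^1$}, J. Inst. Math. Jussieu 18 (2019).
\bibitem{QS} T.~Qiu, B.~Su, \emph{Locally analytic vectors in the completed cohomology of unitary Shimura curves}, arXiv:2505.10290.
\bibitem{RR} J.~Rodrigues Jacinto, J.~E.~Rodr\'iguez Camargo, \emph{Solid locally analytic representations of $p$-adic Lie groups}, Represent. Theory 26 (2022).
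\bibitem{RC} J.~E.~Rodr\'iguez Camargo, \emph{The analytic de Rham stack in rigid geometry}, arXiv:2401.07738.
\bibitem{SS} P.~Schneider, U.~Stuhler, \emph{The cohomology of $p$-adic symmetric spaces}, Invent. Math. 105 (1991).
\bibitem{ST02} P.~Schneider, J.~Teitelbaum, \emph{$p$-adic boundary values}, Ast\'erisque 278 (2002).
\bibitem{ST03} P.~Schneider, J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem{Sch1} P.~Scholze, \emph{Berkovich motives}, arXiv:2412.03382.
\bibitem{Sch2} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
\bibitem{SW} P.~Scholze, J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207 (2020).
\bibitem{Tay} J.~Taylor, \emph{Equivariant vector bundles with connection on Drinfeld symmetric spaces}, arXiv:2406.14543.
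\bibitem{Zel} A.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).
\end{thebibliography}
\end{document}
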